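\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem*{known}{Theorem}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pav}{Pav}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\lmax}{\lambda_{\max}}

\begin{document}

\title{Free Convolution Powers and Optimal Paving}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The free convolution power $\mu^{\boxplus k}$ describes the roots of high derivatives of polynomials and the minors of randomly rotated matrices. We show that it also gives the asymptotically optimal bound in the Kadison--Singer problem. Every positive contraction with diagonal at most $\delta$ splits into $k$ principal blocks whose norms are bounded by the edge of a rescaled free convolution power, up to an error of lower order as $\delta\to0$ or $k\to\infty$. No smaller bound is possible. The main step is a dimension-free theorem: a sum of independent random matrices of small trace norm has an outcome whose largest eigenvalue is essentially at most that of its free model. This yields the sharp constant $2$ in Weaver's problem and a signing of norm at most $(2+o(1))\sqrt D$ for every graph of maximal degree $D$.
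\end{abstract}

\maketitle

\section{Introduction}

\subsection{Free Convolution Powers.}
For a compactly supported probability measure $\mu$ on $\mathbb R$ and real $k\geq1$, the measure $\mu^{\boxplus k}$ is obtained by multiplying the $R$-transform by $k$. Its dilation by $1/k$ arises in two elementary ways. Let $T$ be a large Hermitian $n\times n$ matrix with eigenvalue distribution close to $\mu$.

First, the dilated measure is the limiting eigenvalue distribution of an $(n/k)\times(n/k)$ corner of $UTU^*$, where $U$ is a Haar unitary \cite{NS,ST,Voi}. Second, it is the limiting root distribution of the derivative of order $n-n/k$ of $p(x)=\det(x-T)$. Steinerberger \cite{St} discovered this by a formal argument, and proofs were given in \cite{AGP,HK}. For recent work on complex roots see \cite{Jal,OR}.

The second description says something about minors in a \emph{fixed} basis. If $T_S$ is the principal submatrix indexed by $S$, then
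$$ \sum_{|S|=m}\det(x-T_S)=\frac{p^{(n-m)}(x)}{(n-m)!}.$$
By interlacing, some $T_S$ has no eigenvalue above the largest root of this derivative \cite{Rav}. So there is always one good minor. It is much harder to cover all coordinates by good minors.

\subsection{Paving.}
Let $\Pav(\delta,k)$ be the least number with the following property: for every $n$ and every $n\times n$ matrix $0\preceq T\preceq I$ with $T_{ii}\leq\delta$, there is a partition $S_1,\dots,S_k$ of $\{1,\dots,n\}$ with $\|T_{S_c}\|\leq\Pav(\delta,k)$ for all $c$. The Kadison--Singer problem amounts to showing that $\Pav(\delta,k)<1$ for some $\delta>0$ and some $k$ \cite{Wea}. Marcus, Spielman \& Srivastava \cite{MSS2} solved it by proving
$$\Pav(\delta,k)\leq\big(\sqrt\delta+1/\sqrt k\big)^2 .$$
This was improved for $k=2$ in \cite{BCMS}. For general $k$ it was improved through repeated differentiation in several variables: the average characteristic polynomial over all partitions is
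$$ (k!)^{-n}\,(\partial_1\cdots\partial_n)^{k-1}\det\big(\operatorname{diag}(z_1,\dots,z_n)-T\big)^k\Big|_{z_1=\dots=z_n=x}. $$

\begin{known}[Leake \& Ravichandran \cite{LR}]
If $k\geq2$ and $\delta\leq(1-1/k)^2$, then
\begin{equation}\label{eq:LR}
\Pav(\delta,k)\leq\Big(\sqrt\delta+\sqrt{\tfrac1k-\tfrac{\delta}{k-1}}\Big)^2 .
\end{equation}
\end{known}

Free probability suggests a smaller number. Let $\mu$ be the Bernoulli law with mean $\delta\leq1-1/k$. The support of $\mu^{\boxplus k}$, dilated by $1/k$, has right endpoint
$$ e(\delta,k)=\frac1k\Big(\sqrt{1-\delta}+\sqrt{(k-1)\delta}\Big)^2=\delta+\frac{1-2\delta}{k}+\frac{2\sqrt{\delta(1-\delta)(k-1)}}{k}.$$
This value was proposed in \cite{LR} as a bound for the roots of the polynomial above; see also \cite{LRy}.

\begin{quote}
\textbf{Question.} Can every matrix be paved as well as the free convolution power predicts?
\end{quote}

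For fixed $k$ and $\delta\to0$, all the bounds above are $1/k+(2+o(1))\sqrt{\delta/k}$. The prediction is $1/k+(2+o(1))\sqrt{(k-1)\delta}/k$. For $k=2$ the second terms differ by a factor $\sqrt2$.

\section{The Results}

\subsection{The Paving Function.}
Asymptotically, the answer is yes. Throughout, $C$ denotes an absolute constant which may change from line to line.

\begin{thm}\label{thm:pav}
For all integers $k\geq2$ and all $0<\delta\leq1-1/k$,
$$ e(\delta,k)\leq\Pav(\delta,k)\leq e(\delta,k)+C\sqrt{\delta/k}\;\min(\delta,1/k)^{1/74}.$$
\end{thm}

For $\delta\leq1/2$, the edge $e(\delta,k)$ exceeds the trivial lower bound $\max(\delta,1/k)$ by at least $\sqrt{\delta/k}$. Theorem \ref{thm:pav} therefore determines the nontrivial part of $\Pav$ up to a factor $1+o(1)$, uniformly as $\min(\delta,1/k)\to0$. The lower bound is a routine use of concentration, and the regime $k\to\infty$ follows from \eqref{eq:LR}. The new part is $\delta\to0$ with $k$ fixed or slowly growing. It is a special case of a general principle.

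\subsection{Sums of Small Matrices.}
For a Hermitian matrix $A$ and a centered random Hermitian matrix $X$, set
$$\Lambda(A,X)=\inf_{Z\succ0}\lmax\big(A+Z^{-1}+\E[XZX]\big).$$
By Lehner's formula \cite{Leh,BBH}, this is the top of the spectrum of $A\otimes1+X_{\rm free}$, where $X_{\rm free}$ is the matrix-valued semicircular element with the covariance of $X$. We only use the definition. Taking $Z$ scalar shows that
$$\lmax(A)\leq\Lambda(A,X)\leq\lmax(A)+2\|\E X^2\|^{1/2}.$$

\begin{thm}\label{thm:main}
Let $X_1,\dots,X_n$ be independent random Hermitian $d\times d$ matrices, each taking finitely many values. Suppose that there are deterministic matrices $B_i$ with
$$-B_i\preceq X_i\preceq B_i,\qquad\tr B_i\leq\delta,\qquad\sum_{i=1}^nB_i\preceq I .$$
Let $X=\sum_i(X_i-\E X_i)$ and let $A$ be Hermitian. Then, with positive probability,
$$\lmax(A+X)\leq\Lambda(A,X)+C\delta^{13/24}.$$
In particular, with positive probability, $\|X\|\leq2\|\E X^2\|^{1/2}+C\delta^{13/24}$.
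\end{thm}

The natural size of $X$ is $\sqrt\delta$, so the error is of lower order. It does not depend on $n$, on $d$, or on the ranks. The proof is self-contained and does not use the solution of the Kadison--Singer problem.

\begin{cor}\label{cor:weaver}
Let $v_1,\dots,v_n\in\mathbb C^d$ satisfy $|v_i|^2\leq\delta$ and $V=\sum_iv_iv_i^*\preceq I$. For each $k\geq2$ there is a partition $S_1,\dots,S_k$ with
$$\Big\|\sum_{i\in S_c}v_iv_i^*-\frac Vk\Big\|\leq\frac{2\sqrt{(k-1)\delta}}{k}+C(k\delta)^{13/24}\qquad\text{for all }c.$$
For each fixed $k$, the first term is optimal as $\delta\to0$.
\end{cor}

\begin{cor}\label{cor:graph}
The edges of every finite graph of maximal degree $D$ can be given signs so that the signed adjacency matrix has norm at most $2\sqrt D+CD^{11/24}$.
\end{cor}

\subsection{Some Connections.}
We compare these statements with the closest results known to us.\\

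\textit{Weaver's Problem.} For $k=2$, Corollary \ref{cor:weaver} gives signs with
$$\Big\|\sum_i\pm v_iv_i^*\Big\|\leq(2+o(1))\sqrt\delta,$$
and the constant $2$ is optimal. The constant in \cite{BCMS,LR,MSS2} is $2\sqrt2$. For rank-one summands, the bound $\|X\|\leq c\,\|\E X^2\|^{1/2}$ is attainable with $c=4$ \cite{KLS}, and even with $c=3$ \cite{XXZ}. Bounds of order $\sqrt\delta$ in higher rank are due to Cohen \cite{Coh} and Br\"and\'en \cite{Bra}.\\

\textit{Signings of Graphs.} Bilu \& Linial \cite{BL} conjectured that every $D$-regular graph has a signing of norm at most $2\sqrt{D-1}$, and proved the bound $O(\sqrt{D\log^3D})$. In \cite{MSS1} the conjectured bound is obtained for the largest eigenvalue alone, which settles the bipartite case. Two-sided bounds $O(\sqrt D)$ follow from \cite{MSS2}. Corollary \ref{cor:graph} proves the conjectured bound to leading order for all graphs. Regular graphs of large girth show that the leading term is sharp.\\

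\textit{Intrinsic Freeness.} In \cite{BBH,BH}, a \emph{typical} outcome of $A+X$ is compared with the free model. The error terms there contain powers of $\log d$, which cannot be avoided for typical outcomes. Theorem \ref{thm:main} is a dimension-free counterpart for the \emph{best} outcome.\\

\textit{The Method.} We round fractional choices by counting dimensions, in the tradition of Beck \& Fiala \cite{BF}. Spectral potentials were used for such purposes in \cite{BSS,PV}, and free probability entered discrepancy theory in \cite{BJM}. The idea of using Lehner's formula as a potential, with a variance term that disappears as variables are rounded, is not ours. We recall it from recent algorithmic proofs of the Kadison--Singer theorem by Kathuria \cite{Kat} and by Ezeunala \& Jiang \cite{EJ}. We cite these from memory; as we recall them, their constants are not sharp.

Two devices make the argument lossless here. Indices that interact strongly with the optimizer are set aside, and the potential itself certifies that their total mass is small. For the remaining indices, a Hilbert--Schmidt estimate shows that the feedback of the optimizer is negligible in most directions.

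\section{Proofs}

We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Frobenius norms of a matrix. The Hilbert--Schmidt norm of a linear map is $\|\cdot\|_{\HS}$. If $-B\preceq K\preceq B$, then $K=B^{1/2}QB^{1/2}$ for a Hermitian contraction $Q$. Hence
\begin{equation}\label{eq:dom}
\|K\|\leq\|K\|_2\leq\tr B,\qquad K^2\preceq(\tr B)\,B .
\end{equation}

\subsection{A Direction of Descent.}
Let $B\succeq0$. We call a linear map on matrices \emph{$B$-local} if it is a finite sum
$$ W\mapsto\sum_\alpha c_\alpha K_\alpha WK_\alpha+c\tr(BW)B,$$
where $-2B\preceq K_\alpha\preceq2B$ and the coefficients are real with $\sum_\alpha|c_\alpha|+|c|\leq4$.

\begin{lem}\label{lem:descent}
There is an absolute constant $\eps_0\in(0,1/2]$ such that the following holds for $0<\eps\leq\eps_0$ and $N\geq1$. Let $P\succ0$. For $1\leq i\leq N$, let $B_i\succeq0$ be nonzero, let $-2B_i\preceq G_i\preceq2B_i$, and let $\eta_i$ and $L_i$ be $B_i$-local. Put $g_i=\tr B_i$, $q_i=\tr(PB_i)$ and $\eta=\sum_i\eta_i$. Assume that $1-\eta$ is invertible on Hermitian matrices and that
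$$ g_i\leq\eps^4\quad\text{for all }i,\qquad\qquad\eps\sum_iq_iB_i\preceq P .$$
Then there is $y\in\mathbb R^N$ such that the Hermitian solution $W$ of
$$W-\eta(W)=\sum_iy_i\big(G_i+L_i(I)\big)$$
satisfies
\begin{equation}\label{eq:descent}
\tr(PW^2)+\sum_iy_i\tr\big(PL_i(W)\big)<\sum_iy_i^2\big(\tr(PG_i^2)+2\eps q_ig_i\big).
\end{equation}
\end{lem}

If $\eta$ and the $L_i$ were zero, this would follow by choosing $y$ with random signs. The proof shows that these maps contribute less than the term $2\eps q_ig_i$.

\begin{proof}
Put $\|W\|_P=\|P^{1/2}W\|_2$. Let $\mathcal H$ be the real Hilbert space of Hermitian matrices with this norm, so that $\|W\|_P^2=\tr(PW^2)$ on $\mathcal H$. The assumption on $P$ gives, for every complex matrix $W$,
\begin{equation}\label{eq:bessel}
\sum_iq_i\|B_i^{1/2}W\|_2^2\leq\eps^{-1}\|W\|_P^2 .
\end{equation}

\emph{Step 1: $\eta$ has few large singular values.} Write the matrices occurring in $\eta_i$ as $K_\alpha=B_i^{1/2}Q_\alpha B_i^{1/2}$ with $\|Q_\alpha\|\leq2$. Then $\eta_i(W)=\mathcal J_i(\sqrt{q_i}\,B_i^{1/2}W)$, where
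$$\mathcal J_i(U)=q_i^{-1/2}\Big(\sum_\alpha c_\alpha B_i^{1/2}Q_\alpha UK_\alpha+c\tr(UB_i^{1/2})B_i\Big).$$
Regard $\mathcal J_i$ as a map from complex matrices with the norm $\|\cdot\|_2$ to complex matrices with the norm $\|\cdot\|_P$. By \eqref{eq:dom}, the map $U\mapsto B_i^{1/2}Q_\alpha UK_\alpha$ has Hilbert--Schmidt norm
$$\|P^{1/2}B_i^{1/2}Q_\alpha\|_2\,\|K_\alpha\|_2\leq4g_i\sqrt{q_i}.$$
The map $U\mapsto\tr(UB_i^{1/2})B_i$ has Hilbert--Schmidt norm $\sqrt{g_i}\,\|B_i\|_P\leq g_i\sqrt{q_i}$. Therefore $\|\mathcal J_i\|_{\HS}\leq16g_i$.

Now $\eta$ is the composition of two maps. The first, $W\mapsto(\sqrt{q_i}B_i^{1/2}W)_i$, has norm at most $\eps^{-1/2}$ by \eqref{eq:bessel}. The second, $(U_i)_i\mapsto\sum_i\mathcal J_i(U_i)$, has squared Hilbert--Schmidt norm $\sum_i\|\mathcal J_i\|_{\HS}^2$. Restricting to the real subspace $\mathcal H$ costs at most a factor $2$ in the squared norm. Thus, on $\mathcal H$,
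$$\|\eta\|_{\HS}^2\leq C\eps^{-1}\sum_ig_i^2\leq C\eps^7N .$$
Consequently there is a subspace $F\subset\mathcal H$ with
\begin{equation}\label{eq:F}
\dim F\leq C\eps^{7/2}N,\qquad\|\eta(W)\|_P\leq\eps^{7/4}\|W\|_P\quad\text{for }W\perp F .
\end{equation}

\emph{Step 2: the maps $L_i$.} For Hermitian $W$, locality gives
$$\pm L_i(W)\preceq16\,\|B_i^{1/2}WB_i^{1/2}\|_1\,B_i .$$
This trace norm is at most $g_i\|W\|$, and also at most $\sqrt{g_i}\,\|B_i^{1/2}W\|_2$. Together with \eqref{eq:dom}, we obtain
\begin{equation}\label{eq:L}
\begin{gathered}
\|L_i(I)\|_P\leq Cg_i\sqrt{q_ig_i},\qquad|\tr(PL_i(G_i))|\leq Cq_ig_i^2,\\
|\tr(PL_i(W))|\leq Cq_i\sqrt{g_i}\,\|B_i^{1/2}W\|_2 .
\end{gathered}
\end{equation}
Substitute $y_i=\xi_i/\sqrt{q_ig_i}$, and give $\xi\in\mathbb R^N$ the Euclidean norm. Define maps $\mathsf G,\mathsf H,\mathsf W:\mathbb R^N\to\mathcal H$ and $\mathsf L:\mathcal H\to\mathbb R^N$ by
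\begin{gather*}
\mathsf G\xi=\sum_iy_iG_i,\qquad\mathsf H\xi=\sum_iy_i\big(G_i+L_i(I)\big),\qquad\mathsf W=(1-\eta)^{-1}\mathsf H,\\
(\mathsf LW)_i=\tr(PL_i(W))/\sqrt{q_ig_i}.
\end{gather*}
Let $a_i=\|G_i\|_P/\sqrt{q_ig_i}$, so that $a_i\leq2$. By \eqref{eq:bessel} and \eqref{eq:L},
\begin{equation}\label{eq:four}
\begin{gathered}
\|\mathsf G\|_{\HS}^2=\sum_ia_i^2\leq4N,\qquad\|\mathsf H-\mathsf G\|_{\HS}\leq C\eps^4\sqrt N,\\
\|\mathsf L\|\leq C\eps^{-1/2},\qquad|\tr(\mathsf L\mathsf G)|\leq C\eps^4N .
\end{gathered}
\end{equation}
The left side of \eqref{eq:descent} minus the right side is the quadratic form
$$\mathcal Q(\xi)=\|\mathsf W\xi\|_P^2+\langle\xi,\mathsf L\mathsf W\xi\rangle-\sum_i(a_i^2+2\eps)\xi_i^2 .$$

\emph{Step 3: a negative trace.} Let $\Pi$ be the orthogonal projection of $\mathbb R^N$ onto $\{\xi:\mathsf W\xi\perp F\}$. Then $1-\Pi$ has rank at most $C\eps^{7/2}N$. For $\xi$ in the range of $\Pi$, \eqref{eq:F} gives
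$$\|\mathsf W\xi-\mathsf H\xi\|_P\leq\eps^{7/4}\|\mathsf W\xi\|_P\leq2\eps^{7/4}\|\mathsf H\xi\|_P .$$
With \eqref{eq:four}, this implies $\|(\mathsf W-\mathsf G)\Pi\|_{\HS}\leq C\eps^{7/4}\sqrt N$.

We take the trace of each of the three terms of $\mathcal Q$ over the range of $\Pi$. The first gives
$$\|\mathsf W\Pi\|_{\HS}^2\leq\sum_ia_i^2+C\eps^{7/4}N .$$
The second gives
\begin{align*}
\tr(\mathsf L\mathsf W\Pi)&=\tr(\mathsf L\mathsf G)-\tr\big(\mathsf L\mathsf G(1-\Pi)\big)+\tr\big(\mathsf L(\mathsf W-\mathsf G)\Pi\big)\\
&\leq C\eps^4N+\|\mathsf L\|\,\|\mathsf G\|_{\HS}\|1-\Pi\|_{\HS}+\sqrt N\,\|\mathsf L\|\,\|(\mathsf W-\mathsf G)\Pi\|_{\HS}\\
&\leq C\eps^{5/4}N .
\end{align*}
The third gives at most $-\sum_i(a_i^2+2\eps)+C\eps^{7/2}N$. The total is at most $(-2\eps+C\eps^{5/4})N$, which is negative if $\eps_0$ is small enough. Hence $\mathcal Q(\xi)<0$ for some $\xi$.
\end{proof}

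\subsection{One Round of Rounding.}
Let $\mathcal S_i$ be the set of values taken by $X_i$ with positive probability. For a probability measure $p$ on $\mathcal S_i$, let $m(p)=\sum_xp(x)x$ be its mean.

\begin{lem}\label{lem:round}
Assume the hypotheses of Theorem \ref{thm:main}, with $\sum_iB_i\preceq MI$ in place of $\sum_iB_i\preceq I$, where $\delta,M>0$. Let $0<\eps\leq\eps_0$. There are a set $R\subset\{1,\dots,n\}$ and probability measures $p_i$ on $\mathcal S_i$, which are point masses for $i\notin R$, such that $Y=\sum_i(m(p_i)-\E X_i)$ satisfies
$$ A+Y+\eps^5\sum_{i\in R}B_i\preceq\big(\Lambda(A,X)+4\sqrt{\eps\delta M}\big)I .$$
\end{lem}

\begin{proof}
\emph{Step 1: a minimization problem.} A \emph{state} consists of a matrix $Z\succ0$, two disjoint sets of indices $J$ (active) and $R$ (set aside), and probability measures $p_i$ on $\mathcal S_i$ which are point masses for $i\notin J\cup R$. For a state, put $m_i=m(p_i)$ and $u_i=2-\sum_xp_i(x)^2\in[1,2]$, and define
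$$\eta_i(W)=\sum_xp_i(x)\,(x-m_i)W(x-m_i)+\eps u_i\tr(B_iW)B_i,\qquad\eta=\sum_{i\in J}\eta_i .$$
With $Y$ as in the statement and a number $\rho>0$ to be chosen, let
$$\mathcal M=A+Y+Z^{-1}+\eta(Z)+\eps^5\sum_{i\in R}B_i,\qquad\Phi=\lmax(\mathcal M)+\rho\tr Z .$$

We first exhibit a state with small $\Phi$. Let $\theta=\sqrt{\eps\delta M}$. Choose $Z_1$ attaining the infimum in $\Lambda(A,X)$ up to $\theta/2$, and put $Z_0=(Z_1^{-1}+\theta I)^{-1}$. Then $Z_0\preceq Z_1$ and $\|Z_0\|\leq1/\theta$. Fix $\rho=\theta/(2\tr Z_0)$. Consider the state with $Z=Z_0$, all indices active, and $p_i$ the law of $X_i$. It has $Y=0$ and
$$\eta(Z_0)\preceq\E[XZ_1X]+(2\eps\delta M/\theta)\,I .$$
So its value of $\Phi$ is at most $\Lambda(A,X)+4\theta$.

Since $\Phi\geq\|Z^{-1}\|+\rho\tr Z-\mathrm{const}$, the minimum of $\Phi$ over all states is attained. Among the minimizers choose one with $|J|$ smallest. It suffices to prove that $J$ is empty, because then $A+Y+\eps^5\sum_{i\in R}B_i\preceq\mathcal M\preceq\Phi I$.

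Suppose that $J\neq\emptyset$, and let $i\in J$. Then $p_i$ is not a point mass, since otherwise we could delete $i$ from $J$ without increasing $\mathcal M$. In particular $B_i\neq0$. Moreover
\begin{equation}\label{eq:small}
g_i:=\tr(B_iZ)<\eps^4 .
\end{equation}
Indeed, otherwise $\eta_i(Z)\succeq\eps^5B_i$, and we could move $i$ from $J$ to $R$.

\emph{Step 2: first variation in $Z$.} On Hermitian matrices define
$$\mathcal L(D)=Z^{-1}DZ^{-1}-\eta(D).$$
This map is self-adjoint for the trace inner product. Let $\mathcal P$ be the compact convex set of matrices $P\succeq0$ of trace one whose range lies in the top eigenspace of $\mathcal M$. The one-sided derivative of $\Phi$ as $Z$ moves in the direction $D$ is
$$\max_{P\in\mathcal P}\tr\big(D(\rho I-\mathcal L(P))\big).$$
It is nonnegative for every $D$. By the separation theorem, some $P\in\mathcal P$ satisfies $\mathcal L(P)=\rho I$, that is,
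\begin{equation}\label{eq:stat}
Z^{-1}PZ^{-1}=\eta(P)+\rho I .
\end{equation}
This has two consequences. First, $P\succ0$, so the top eigenspace is the whole space and $\mathcal M=\lambda I$ for some $\lambda$. Second, the positive map $D\mapsto Z\eta(D)Z$ sends $P$ to $P-\rho Z^2\preceq(1-c)P$ for some $c>0$. Its powers therefore tend to zero, and $\mathcal L$ is invertible.

\emph{Step 3: second variation.} For each $i\in J$ choose distinct $x_i,x_i'$ in the support of $p_i$, and let $G_i=x_i-x_i'$. Fix $y\in\mathbb R^J$. For small real $t$ of either sign, transfer the mass $ty_i$ from $x_i'$ to $x_i$. This changes $Y$ to $Y+t\sum_iy_iG_i$. It changes $\eta_i(W)$ to
$$\eta_i(W)+ty_iL_i(W)-t^2y_i^2\big(G_iWG_i+2\eps\tr(B_iW)B_i\big),$$
where
\begin{align*}
L_i(W)={}&(x_i-m_i)W(x_i-m_i)-(x_i'-m_i)W(x_i'-m_i)\\
&-2\eps\big(p_i(x_i)-p_i(x_i')\big)\tr(B_iW)B_i .
\end{align*}
At the same time replace $Z$ by $Z+tD+t^2D'$. Then $\mathcal M$ becomes
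$$\lambda I+t\big(H-\mathcal L(D)\big)+t^2\big(\Omega-\mathcal L(D')\big)+O(t^3),$$
where $H=\sum_iy_i(G_i+L_i(Z))$ and
$$\Omega=Z^{-1}DZ^{-1}DZ^{-1}+\sum_iy_iL_i(D)-\sum_iy_i^2\big(G_iZG_i+2\eps g_iB_i\big).$$
Choose $D=\mathcal L^{-1}(H)$ and then $D'=\mathcal L^{-1}(\Omega)$. The change in $\Phi$ is now $t\rho\tr D+t^2\rho\tr D'+O(t^3)$. Minimality forces $\tr D=0$ and $\tr D'\geq0$. Since $\mathcal L$ is self-adjoint and $\mathcal L(P)=\rho I$, we conclude that
\begin{equation}\label{eq:second}
\tr(P\Omega)=\rho\tr D'\geq0\qquad\text{for every }y\in\mathbb R^J .
\end{equation}

\emph{Step 4: the contradiction.} We change coordinates so that $Z$ becomes the identity. Put
$$\hat P=Z^{-1/2}PZ^{-1/2},\qquad\hat B_i=Z^{1/2}B_iZ^{1/2},\qquad\hat G_i=Z^{1/2}G_iZ^{1/2}.$$
Put $\hat\eta_i(W)=Z^{1/2}\eta_i(Z^{1/2}WZ^{1/2})Z^{1/2}$, and define $\hat\eta$ and $\hat L_i$ in the same way.

The matrices $G_i$ and $x-m_i$, for $x\in\mathcal S_i$, lie between $-2B_i$ and $2B_i$. Hence $-2\hat B_i\preceq\hat G_i\preceq2\hat B_i$, and $\hat\eta_i$ and $\hat L_i$ are $\hat B_i$-local. By \eqref{eq:small}, $\tr\hat B_i=g_i<\eps^4$. With $q_i=\tr(\hat P\hat B_i)=\tr(PB_i)$, equation \eqref{eq:stat} gives
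$$\hat P=\hat\eta(\hat P)+\rho Z\succeq\eps\sum_{i\in J}q_i\hat B_i .$$
If $D=Z^{1/2}WZ^{1/2}$, then $Z^{1/2}\mathcal L(D)Z^{1/2}=W-\hat\eta(W)$. So $1-\hat\eta$ is invertible, and the equation $\mathcal L(D)=H$ reads
$$W-\hat\eta(W)=\sum_iy_i\big(\hat G_i+\hat L_i(I)\big).$$
Finally,
$$\tr(P\Omega)=\tr(\hat PW^2)+\sum_iy_i\tr\big(\hat P\hat L_i(W)\big)-\sum_iy_i^2\big(\tr(\hat P\hat G_i^2)+2\eps q_ig_i\big).$$
By Lemma \ref{lem:descent}, this is negative for some $y$, contradicting \eqref{eq:second}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}.}
We keep the parameter $M$ for the moment, and write $\Lambda=\Lambda(A,X)$.

\emph{Step 1: the indices set aside have small mass.} By \eqref{eq:dom},
$$\E X^2\preceq\sum_i\E X_i^2\preceq\delta MI .$$
Apply Lemma \ref{lem:round} to the matrices $X_i\oplus X_i\oplus(-X_i)$. They are dominated by $B_i\oplus B_i\oplus B_i$, which has trace at most $3\delta$. As the deterministic matrix take
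$$(A-\Lambda I)\oplus(-2\sqrt{\delta M}\,I)\oplus(-2\sqrt{\delta M}\,I).$$
Block diagonal choices of $Z$ show that the quantity $\Lambda$ of this enlarged system is at most $0$. Since $4\sqrt3\leq7$, the three blocks give
$$\lmax(A+Y)\leq\Lambda+7\sqrt{\eps\delta M},\qquad\pm Y+\eps^5\sum_{i\in R}B_i\preceq9\sqrt{\delta M}\,I .$$
In particular,
\begin{equation}\label{eq:left}
\|Y\|\leq9\sqrt{\delta M},\qquad\sum_{i\in R}B_i\preceq9\eps^{-5}\sqrt{\delta M}\,I .
\end{equation}
What remains to be rounded is a system of independent matrices with laws $p_i$, $i\in R$. It satisfies the same hypotheses with $M$ replaced by $9\eps^{-5}\sqrt{\delta M}$. Adding $Y$ to any outcome of its centered sum gives an outcome of $X$.

\emph{Step 2: a bound of the right order.} Fix $\delta$. Let $f(M)$ be the supremum, over all systems with parameters $\delta$ and $M$, of the smallest value of $\|X\|$ among the outcomes. The function $f$ is nondecreasing and $f(M)\leq2M$. Taking $\eps=\eps_0$ and $K=9\eps_0^{-5}$ in \eqref{eq:left} gives
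$$f(M)\leq9\sqrt{\delta M}+f\big(K\sqrt{\delta M}\big).$$
We claim that $f(M)\leq8K\sqrt{\delta M}$. For $M\leq16K^2\delta$ this follows from $f(M)\leq2M$. For larger $M$ we have $K\sqrt{\delta M}\leq M/4$. Induction over the ranges $M\leq4^j\cdot16K^2\delta$ then gives
$$f(M)\leq(9+4K)\sqrt{\delta M}\leq8K\sqrt{\delta M}.$$

\emph{Step 3: the sharp bound.} Let $M=1$. If $\delta>\eps_0^{12}$, the theorem is trivial, because $\lmax(A+X)\leq\Lambda+2$. Otherwise apply Step 1 with $\eps=\delta^{1/12}$, and round the indices in $R$ using Step 2. This gives an outcome with
$$\lmax(A+X)\leq\Lambda+7\sqrt{\eps\delta}+8K\big(9\eps^{-5}\delta^{3/2}\big)^{1/2}=\Lambda+(7+24K)\,\delta^{13/24}.$$
The bound on $\|X\|$ follows by applying this to $X_i\oplus(-X_i)$ with $A=0$. \qed

\subsection{Proof of the Corollaries.}
For Corollary \ref{cor:weaver}, let $c(i)$ be independent and uniform in $\{1,\dots,k\}$. Take
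$$X_i=v_iv_i^*\otimes e_{c(i)}e_{c(i)}^*,\qquad B_i=v_iv_i^*\otimes I_k .$$
Then $\tr B_i\leq k\delta$ and $\sum_iB_i\preceq I$. The matrix $X$ is block diagonal with blocks $\sum_{c(i)=c}v_iv_i^*-V/k$, and
$$\E X^2=\frac{k-1}{k^2}\sum_i|v_i|^2v_iv_i^*\otimes I_k\preceq\frac{(k-1)\delta}{k^2}\,I .$$
Now apply Theorem \ref{thm:main}. Optimality is proved in the next subsection.

For Corollary \ref{cor:graph}, attach to each edge $\{a,b\}$ the matrix $\pm(e_ae_b^*+e_be_a^*)/D$, with a uniform random sign. It is dominated by $(e_ae_a^*+e_be_b^*)/D$. Theorem \ref{thm:main} applies with $\delta=2/D$, and $\E X^2\preceq I/D$. Multiplying the resulting bound by $D$ proves the claim. \qed

\subsection{Proof of Theorem \ref{thm:pav}.}
\emph{The upper bound.} Write $e=e(\delta,k)$. We prove two estimates and use each in its own range. The first is
\begin{equation}\label{eq:largek}
\Pav(\delta,k)-e\leq4\sqrt{\delta/k}\;k^{-1/2}.
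\end{equation}
If $\delta\leq(1-1/k)^2$, then \eqref{eq:LR} gives $\Pav(\delta,k)\leq(\sqrt\delta+\sqrt{(1-\delta)/k})^2$. This exceeds $e$ by
$$\frac\delta k+2\sqrt{\frac{\delta(1-\delta)}k}\Big(1-\sqrt{1-\tfrac1k}\Big)\leq3\sqrt{\delta/k}\;k^{-1/2}.$$
If $(1-1/k)^2<\delta\leq1-1/k$, then $e\geq\delta\geq1-2/k$ and $\delta\geq1/4$. In this case \eqref{eq:largek} follows from $\Pav\leq1$.

For the second estimate, write $T$ as the Gram matrix of vectors $v_i$. Then $|v_i|^2\leq\delta$, $\sum_iv_iv_i^*\preceq I$, and $\|T_S\|=\|\sum_{i\in S}v_iv_i^*\|$. Since $\sqrt{1-\delta}\geq1-\delta$, we have
$$e\geq\frac1k+\frac{2\sqrt{(k-1)\delta}}k-2\delta\sqrt{\delta/k}.$$
Corollary \ref{cor:weaver} therefore gives
\begin{equation}\label{eq:smalld}
\Pav(\delta,k)-e\leq\sqrt{\delta/k}\,\big(2\delta+Ck^{25/24}\delta^{1/24}\big).
\end{equation}
If $k\leq\delta^{-1/37}$, then $\min(\delta,1/k)=\delta$ and the bracket in \eqref{eq:smalld} is at most $C\delta^{1/74}$. If $k\geq\delta^{-1/37}$, then $k^{-1/2}\leq\min(\delta,1/k)^{1/74}$ and we use \eqref{eq:largek}.

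\emph{The lower bound.} Fix $0<\delta'<\delta$ and $\gamma>0$. Let $T=UT_0U^*$, where $T_0$ is a projection of rank $\lfloor\delta'n\rfloor$ in $\mathbb C^n$ and $U$ is a Haar unitary. The diagonal entries of $T$ have a beta distribution concentrated at $\delta'$. With probability tending to one, all of them are at most $\delta$.

Let $m=\lceil n/k\rceil$ and $h(x)=\max(x-e(\delta',k)+\gamma,0)$. For $|S|=m$, put
$$F_S(U)=\frac1m\tr h(T_S).$$
The mean of $F_S$ does not depend on $S$. It converges to the integral of $h$ against the dilated free convolution power of the Bernoulli law with mean $\delta'$ \cite{NS,Voi}. This limit is positive, since $e(\delta',k)$ belongs to the support.

By the Hoffman--Wielandt inequality, $F_S$ is $2m^{-1/2}$-Lipschitz for the Frobenius norm. An $\ell$-Lipschitz function on the unitary group deviates from its mean by $s$ with probability at most $2\exp(-cns^2/\ell^2)$, where $c>0$ is absolute \cite{MM}. Hence $\mathbb P(F_S=0)\leq2\exp(-c'n^2)$ for large $n$, with $c'>0$ independent of $n$.

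There are at most $2^n$ sets $S$. So, with probability tending to one, every $S$ of size $m$ has $\|T_S\|>e(\delta',k)-\gamma$. Every partition into $k$ sets has a part containing such an $S$. Letting $\gamma\to0$ and $\delta'\to\delta$ gives $\Pav(\delta,k)\geq e(\delta,k)$.

These examples are projections, so they are Gram matrices of vectors with $V=I$. For fixed $k$ we have $e(\delta,k)=1/k+2\sqrt{(k-1)\delta}/k+O(\delta)$. This proves the optimality claim in Corollary \ref{cor:weaver}. \qed\\

\textbf{Remarks.} The results are asymptotic, and we have not optimized the exponents. We do not know whether $\Pav(\delta,k)=e(\delta,k)$ for fixed $\delta$ and $k$. We also make no claim about the exact value $2\sqrt{D-1}$ for signings. Theorem \ref{thm:pav} concerns the upper edge; Corollary \ref{cor:weaver} controls both edges, but it is sharp only when $k$ is small compared to a power of $1/\delta$. The optimal constant for two-sided paving of Hermitian matrices with zero diagonal, as $k\to\infty$, is not determined here.

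The trace in Theorem \ref{thm:main} cannot be replaced by the operator norm. Let $X_i$ be a random sign times multiplication by $s_i/n$ on functions of $s\in\{-1,1\}^n$, and let $B_i=I/n$. Then $\|\E X^2\|=\|B_i\|=1/n$, but every outcome has $\|X\|=1$.

\begin{thebibliography}{99}
\bibitem{AGP} O. Arizmendi, J. Garza-Vargas and D. Perales, Finite free cumulants: multiplicative convolutions, genus expansion and infinitesimal distributions, Trans. Amer. Math. Soc. 376 (2023).
\bibitem{BBH} A. Bandeira, M. Boedihardjo and R. van Handel, Matrix concentration inequalities and free probability, Invent. Math. 234 (2023).
\bibitem{BJM} N. Bansal, H. Jiang and R. Meka, Resolving matrix Spencer conjecture up to poly-logarithmic rank, STOC 2023.
\bibitem{BSS} J. Batson, D. Spielman and N. Srivastava, Twice-Ramanujan sparsifiers, SIAM J. Comput. 41 (2012).
\bibitem{BF} J. Beck and T. Fiala, ``Integer-making'' theorems, Discrete Appl. Math. 3 (1981).
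\bibitem{BL} Y. Bilu and N. Linial, Lifts, discrepancy and nearly optimal spectral gap, Combinatorica 26 (2006).
\bibitem{BCMS} M. Bownik, P. Casazza, A. Marcus and D. Speegle, Improved bounds in Weaver and Feichtinger conjectures, J. Reine Angew. Math. 749 (2019).
\bibitem{BH} T. Brailovskaya and R. van Handel, Universality and sharp matrix concentration inequalities, Geom. Funct. Anal. 34 (2024).
\bibitem{Bra} P. Br\"and\'en, Hyperbolic polynomials and the Kadison--Singer problem, preprint, 2018.
\bibitem{Coh} M. Cohen, Improved spectral sparsification and Kadison--Singer for sums of higher-rank matrices, lecture, Banff, 2016.
\bibitem{EJ} E. Ezeunala and H. Jiang, preprint on a polynomial time algorithm for Kadison--Singer, 2026 (cited from memory).
\bibitem{HK} J. Hoskins and Z. Kabluchko, Dynamics of zeroes under repeated differentiation, Exp. Math. 32 (2023).
\bibitem{Jal} J. Jalowy, Heat flow and repeated differentiation of polynomials with i.i.d. roots, arXiv:2609.24867.
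\bibitem{Kat} T. Kathuria, preprints on free probability and matrix discrepancy, 2026 (cited from memory).
\bibitem{KLS} R. Kyng, K. Luh and Z. Song, Four deviations suffice for rank 1 matrices, Adv. Math. 375 (2020).
\bibitem{LR} J. Leake and M. Ravichandran, Mixed determinants and the Kadison--Singer problem, Math. Ann. 377 (2020).
\bibitem{LRy} J. Leake and N. Ryder, On the further structure of the finite free convolutions, preprint, 2018.
\bibitem{Leh} F. Lehner, Computing norms of free operators with matrix coefficients, Amer. J. Math. 121 (1999).
\bibitem{MSS1} A. Marcus, D. Spielman and N. Srivastava, Interlacing families I: Bipartite Ramanujan graphs of all degrees, Ann. of Math. 182 (2015).
\bibitem{MSS2} A. Marcus, D. Spielman and N. Srivastava, Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem, Ann. of Math. 182 (2015).
\bibitem{MM} E. Meckes and M. Meckes, Spectral measures of powers of random matrices, Electron. Commun. Probab. 18 (2013).
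\bibitem{NS} A. Nica and R. Speicher, On the multiplication of free $N$-tuples of noncommutative random variables, Amer. J. Math. 118 (1996).
\bibitem{OR} S. O'Rourke, Repeated differentiation of random polynomials with i.i.d. rotationally invariant roots, arXiv:2609.23909.
\bibitem{PV} L. Pesenti and A. Vladu, Discrepancy minimization via regularization, SODA 2023.
\bibitem{Rav} M. Ravichandran, Principal submatrices, restricted invertibility, and a quantitative Gauss--Lucas theorem, Int. Math. Res. Not. (2020).
\bibitem{ST} D. Shlyakhtenko and T. Tao, Fractional free convolution powers, Indiana Univ. Math. J. 71 (2022).
\bibitem{St} S. Steinerberger, Free convolution powers via roots of polynomials, arXiv:2009.03869.
\bibitem{Voi} D. Voiculescu, Limit laws for random matrices and free products, Invent. Math. 104 (1991).
\bibitem{Wea} N. Weaver, The Kadison--Singer problem in discrepancy theory, Discrete Math. 278 (2004).
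\bibitem{XXZ} J. Xie, Z. Xu and Z. Zhu, Upper and lower bounds for matrix discrepancy, J. Fourier Anal. Appl. 28 (2022).
\end{thebibliography}

\end{document}
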